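\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{question}[thm]{Question}
\newtheorem{ithm}{Theorem}
\newtheorem{iquest}{Question}
\newtheorem{idefi}{Definition}

\def\J{\mathscr{J}}
\def\O{\mathcal{O}}
\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\A{\mathbb{A}}
\def\g{\mathfrak{g}}
\def\m{\mathfrak{m}}
\def\sing{\mathrm{sing}}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title[The Nash problem in arbitrary characteristic]{The Nash problem for surfaces in arbitrary characteristic, and arcs on nilpotent orbit closures}
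\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Nash map is bijective for every surface over a perfect field of any characteristic. This follows from an inequality valid in all dimensions: if one maximal divisorial set of arcs is strictly contained in another, then the log discrepancy measured by any regular pluricanonical form drops by at least one. The inequality extends the theorem of de Fernex and Docampo on terminal valuations to positive characteristic. It also gives new Nash components in characteristic zero, for instance from all divisors of discrepancy at most one over a terminal singularity. As an application, we solve the Nash problem for the closures of even nilpotent orbits and of all nilpotent orbits of type $\mathbf{A}$.
\end{abstract}

\maketitle

\section{Introduction}

We fix a perfect field $k$ of arbitrary characteristic. A \emph{variety} is an integral separated $k$-scheme of finite type. A \emph{surface} is a variety of dimension two, normal or not.

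Let $X$ be a variety, with jet schemes $\J_m(X)$, arc space $\J_\infty(X)=\varprojlim\J_m(X)$ and projection $\pi_X\colon\J_\infty(X)\to X$. A \emph{Nash component} of $X$ is an irreducible component of $\pi_X^{-1}(X_\sing)$ which is not contained in $\J_\infty(X_\sing)$. A \emph{resolution} is a proper birational morphism $f\colon Y\to X$ from a smooth variety which is an isomorphism over $X\setminus X_\sing$. A divisor over $X$ is \emph{essential} if, on every resolution, the closure of its centre is an irreducible component of $f^{-1}(X_\sing)$.

When $X$ has a resolution, Nash \cite{Na} attached an essential divisor to each Nash component and showed that the resulting \emph{Nash map} is injective; see \cite{IK} for arbitrary characteristic. He asked whether it is bijective. The answer is negative in dimension at least three \cite{IK,dF13,JK}. The main positive results are the following.

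\begin{ithm}[\cite{FP,dFD}]\label{i:known}
Suppose that $k$ is algebraically closed of characteristic zero.
\begin{itemize}
\item[1)] The Nash map of a surface is bijective.
\item[2)] In any dimension, each exceptional divisor of a minimal model over $X$ is in the image of the Nash map.
\end{itemize}
\end{ithm}

The proof of (1) by Fern\'andez de Bobadilla and Pe Pereira is topological. The proof of (2) by de Fernex and Docampo uses a ramification formula which fails in the presence of inseparability. In positive characteristic, (1) is known for special classes, such as toric singularities \cite{IK} and rational double points \cite{dFW}. To our knowledge the general case has remained open; we refer to \cite{dF18} for a survey.

\begin{iquest}\label{i:q}
Does Theorem~\ref{i:known} hold in positive characteristic?
\end{iquest}

We show that it does.

\subsection*{Motivations}
For a local complete intersection, questions about the irreducibility of jet schemes can be settled by counting dimensions. This is the starting point of Musta\c{t}\u{a}'s theorem \cite{Mu}. Moreau and Yu \cite{MY} showed how differently nilpotent orbit closures behave. For instance, if $\O\subset\mathfrak{sl}_N(\C)$ has a non rectangular partition, then for every $m\ge1$ the $m$-jets centred in $\overline\O\setminus\O$ form a set of dimension at least $(m+1)\dim\O$, although $\overline\O$ has rational singularities. Referring to Nash, they asked what the jet schemes reveal about these singularities.

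Since $\J_\infty(\overline\O)$ is irreducible, the excess components disappear in the limit. This suggests looking for a dimension count which works on the arc space itself and needs no hypothesis on the equations of $X$. We give such a count. It involves only transcendence degrees, so inseparability does not affect it.

\subsection*{Main results}
Our first result answers Question~\ref{i:q} for surfaces (cf.~Theorem~\ref{t:surf}).

\begin{ithm}\label{i:surf}
The Nash map of every surface over $k$ is bijective.
\end{ithm}

Let $X$ be a variety of dimension $n\ge1$. A \emph{divisorial valuation over $X$} is a valuation $v=b\ord_D$, where $b\in\N^*$ and $D$ is a prime divisor on a normal variety with a birational morphism to $X$. The arcs which induce $v$ have an irreducible closure $C(v)\subset\J_\infty(X)$. We write $\codim C(v)$ for the Krull dimension of the local ring of $\J_\infty(X)$ at the generic point of $C(v)$.

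\begin{idefi}
A \emph{pluricanonical form} is a nonzero element $\eta$ of $(\bigwedge^n\Omega_{k(X)/k})^{\otimes r}$, for some $r\in\N^*$. For $v=b\ord_D$ we set
$$A_\eta(v)=b\Bigl(1+\frac{\ord_D\eta}{r}\Bigr).$$
The form $\eta$ is \emph{regular over} an open subset $U\subset X$ if $\ord_D\eta\ge0$ for every divisor $D$ over $U$.
\end{idefi}

Theorem~\ref{i:surf} is deduced from the next statement (cf.~Theorem~\ref{t:main}), whose proof uses neither resolutions nor minimal models.

\begin{ithm}\label{i:main}
Let $v,w$ be divisorial valuations over $X$, and let $\eta$ be regular over a neighbourhood of the centre of $v$. If $C(v)\subsetneq C(w)$, then
$$A_\eta(w)\le A_\eta(v)-1.$$
\end{ithm}

For a normal variety $Y$ with $K_Y$ $\Q$-Cartier, let $A_Y(v)$ be the log discrepancy of $v$. Thus $A_Y(b\ord_D)$ is $b$ times one plus the discrepancy of $D$. By a \emph{nef model} over $X$ we mean a projective birational morphism $f\colon Y\to X$ such that $Y$ has canonical singularities and $K_Y$ is $f$-nef. Minimal models over $X$ and projective crepant resolutions are examples. In characteristic zero a nef model always exists \cite{BCHM}. We obtain the following (cf.~Theorem~\ref{t:nef}).

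\begin{ithm}\label{i:nef}
Let $Y\to X$ be a nef model and $v$ a divisorial valuation over $X$. Let $\mu\ge1$ be the infimum of $A_Y$ on the divisorial valuations centred in $X_\sing$.
\begin{itemize}
\item[1)] If $v$ is centred in $X_\sing$ and $A_Y(v)<\mu+1$, then $C(v)$ is a Nash component.
\item[2)] We have $\codim C(v)\le A_Y(v)$, with equality if $Y$ is smooth at the centre of $v$.
\end{itemize}
\end{ithm}

The case $A_Y(v)=1$ gives Theorem~\ref{i:known},(2) in every characteristic. The other cases go beyond it even over $\C$. For example, every divisor of discrepancy at most one over the singular locus of a terminal variety gives a Nash component. Earlier results in this direction were obtained from explicit equations, for singularities of type $cA$ in \cite{JK} and of type $cA/r$ in \cite{Ch}. Part (2) complements the computation in \cite{MR,dFD20} of the embedding dimension of the same local ring, which is the Mather log discrepancy.

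We then return to nilpotent orbits (cf.~Proposition~\ref{p:even} and Theorem~\ref{t:A}).

\begin{ithm}\label{i:nil}
Let $\O$ be a nilpotent orbit of a complex reductive Lie algebra $\g$. If $\O$ is even, or if $\g=\mathfrak{sl}_N(\C)$, then the Nash map of $\overline\O$ is bijective.
\end{ithm}

Let us describe the proof of Theorem~\ref{i:main}. Following Lejeune-Jalabert \cite{LJ} and Reguera \cite{Re}, we realize a specialization of arcs by a one-parameter family, called a wedge. The general member of this family may come back to a given hypersurface at nonzero values of its parameter. These are the \emph{returns} which play a central role in \cite{FP}. We expand the general member at the origin and at each return, and we compare the transcendence degree of all these Taylor coefficients with that of the coefficients of the special member. The position of a return adds at most one parameter, while the regularity of $\eta$ forces each return to impose at least one condition. This comparison is the new step. It uses Weierstrass division, in the spirit of Drinfeld's proof of the formal arc theorem \cite{Dr}.

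\subsection*{Organization of the paper}
Section~\ref{S:gen} collects standard facts on arcs. In Section~\ref{S:adm} we extend $A_\eta$ to a function on arcs. In Section~\ref{S:wedge} we prove that this function increases by at least one under proper specialization. Nef models and surfaces are treated in Section~\ref{S:csq}. Section~\ref{S:app} contains the applications to nilpotent orbits, two examples and a question.

\section{Generalities on arc spaces}\label{S:gen}

References for this section are \cite{IK,ELM,Is}.

An \emph{arc} over a field $L\supset k$ is a $k$-morphism $\gamma\colon\Spec L[[t]]\to X$. It defines a point of $\J_\infty(X)$, which we denote by the same letter. Conversely, each point defines an arc over its residue field. The \emph{centre} of $\gamma$ is $\pi_X(\gamma)$. The arc is \emph{dominant} if it maps the generic point to the generic point of $X$; it then induces a valuation $\ord_\gamma$ of $k(X)$.

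If $X$ is affine, the points of $\J_\infty(X)$ with values in a $k$-algebra $R$ are the $k$-algebra homomorphisms $k[X]\to R[[t]]$. For $g\in k[X]$ we write
$$g(\gamma)=\sum_{j\ge0}g^{(j)}(\gamma)\,t^j .$$
The functions $g^{(j)}$, with $g$ in a set of generators of $k[X]$, generate $k[\J_\infty(X)]$.

Let $v=b\ord_D$, with $D$ a prime divisor on $Y\to X$. As $k$ is perfect, we may shrink $Y$ so that $Y$ and $D$ are smooth. The arcs of $Y$ with order of contact exactly $b$ along $D$ form an irreducible set. Let $\alpha_v\in\J_\infty(X)$ be the image of its generic point. This arc is dominant and induces $v$. Any other dominant arc inducing $v$ maps $\O_{Y,D}$ into $L[[t]]$, so it lifts to $Y$ and is a specialization of $\alpha_v$. Hence
$$C(v)=\overline{\{\alpha_v\}},$$
and $C(v)$ determines $v$.

\begin{lemma}\label{l:res}
Let $f\colon Y\to X$ be a resolution. Let $Z_1,\dots,Z_m$ be the irreducible components of $f^{-1}(X_\sing)$, and let $v_i$ be the order of vanishing at the generic point of $Z_i$.
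\begin{itemize}
\item[1)] The Nash components are the maximal sets among $C(v_1),\dots,C(v_m)$.
\item[2)] Suppose that $X$ is a surface or that $k$ has characteristic zero. If $C(v_i)\not\subset C(v_j)$ for all $i\ne j$, then the Nash map is bijective.
\end{itemize}
\end{lemma}

\begin{proof}
Since $Y$ is smooth, $\pi_Y^{-1}(Z_i)$ is irreducible and its generic arc induces $v_i$. It contains the lift of $\alpha_{v_i}$, so the closure of its image is $C(v_i)$. An arc not contained in $X_\sing$ lifts to $Y$ by properness. Therefore
$$\pi_X^{-1}(X_\sing)=\J_\infty(X_\sing)\cup C(v_1)\cup\dots\cup C(v_m),$$
and (1) follows. The Nash map sends a Nash component $C(v_i)$ to the divisor defining $v_i$.

Under the hypotheses of (2), there is a resolution which dominates $Y$ and agrees with the blow-up of $Z_i$ over a neighbourhood of the generic point of $Z_i$. An essential divisor is centred at the generic point of some $Z_i$, and this second resolution shows that its valuation is $v_i$. So the Nash map is surjective.
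\end{proof}

\section{Admissible arcs}\label{S:adm}

In this section, and in Section~\ref{S:wedge} up to Corollary~\ref{c:spec}, $X$ is an affine variety of dimension $n$ and $\eta$ is a pluricanonical form of weight $r$ which is regular over $X$.

Since $k$ is perfect, we can choose generators $x_1,\dots,x_n,y_1,\dots,y_s$ of $k[X]$ such that $k(X)$ is finite and separable over $k(x)=k(x_1,\dots,x_n)$. Let $I$ be the ideal of $X$ in $\A^{n+s}$. Set $\omega=dx_1\wedge\dots\wedge dx_n$ and write
$$\eta=\frac{g_1}{g_2}\,\omega^{\otimes r},$$
where $g_1,g_2$ are polynomials which are not in $I$.

For each $i$, choose a polynomial $F_i(x,y_i)\in I$ such that $F_i':=\partial F_i/\partial y_i\notin I$. The scheme $F_1=\dots=F_s=0$ is \'etale over $\A^n$ at the generic point of $X$, so it coincides with $X$ near that point. We can thus fix a polynomial $h\notin I$ such that
\begin{equation}\label{e:h}
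hI\subset(F_1,\dots,F_s)\qquad\text{and}\qquad g_1g_2F_1'\cdots F_s'\ \text{ divides }\ h .
\end{equation}

For an arc $\gamma$ and $M\in\N$, let $k_M(\gamma)$ be the field generated over $k$ by the $x_i^{(j)}(\gamma)$ with $1\le i\le n$ and $j<M$. Set
$$\delta_M(\gamma)=\trdeg_k k_M(\gamma).$$
This is the dimension of the closure of the image of $\gamma$ in $\J_{M-1}(\A^n)=\A^{nM}$. The sequence $nM-\delta_M(\gamma)$ is nonnegative and nondecreasing.

\begin{defi}\label{d:adm}
An arc $\gamma$ is \emph{admissible} if $h(\gamma)\ne0$. In that case we set
$$c(\gamma)=\lim_{M\to\infty}\bigl(nM-\delta_M(\gamma)\bigr)\in\N\cup\{\infty\},\qquad
a(\gamma)=c(\gamma)+\frac{\ord_tg_1(\gamma)-\ord_tg_2(\gamma)}{r}.$$
\end{defi}

These quantities depend only on the point of $\J_\infty(X)$. Dominant arcs are admissible. If an admissible arc $\alpha$ is a specialization of $\beta$, then $\beta$ is admissible and $c(\beta)\le c(\alpha)$.

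\begin{lemma}\label{l:alg}
Let $\gamma$ be admissible and $\theta\in k[\J_\infty(X)]$. Then $\theta(\gamma)$ is algebraic over $k_M(\gamma)$ for all large $M$.
\end{lemma}

\begin{proof}
We may suppose that $\gamma$ is defined over an algebraically closed field $L$. Let $L_0=\bigcup_Mk_M(\gamma)$. The polynomial $F_i(x(\gamma),T)\in L_0[[t]][T]$ is nonzero because $F_i'(\gamma)\ne0$. The group $\mathrm{Aut}(L/L_0)$ permutes its finitely many roots in $L[[t]]$. So each $y_i^{(j)}(\gamma)$ has a finite orbit, and is therefore algebraic over $L_0$. The function $\theta$ involves only finitely many coefficients, whence the lemma.
\end{proof}

The next computation is a form of the change of variables lemma of Denef and Loeser \cite{DL}.

\begin{lemma}\label{l:div}
For every divisorial valuation $v$ over $X$, we have $c(\alpha_v)=A_\omega(v)$ and $a(\alpha_v)=A_\eta(v)$.
\end{lemma}

\begin{proof}
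Write $v=b\ord_D$, with $D\subset Y$. After shrinking $Y$, there are \'etale coordinates $u_1,\dots,u_n$ such that $D=\{u_1=0\}$ and such that the determinant of $J=(\partial x_i/\partial u_j)$ is a unit times $u_1^{\kappa}$, where $\kappa=\ord_D\omega$. Set $e=b\kappa$ and take $M>2e+b$.

Let $W\subset\J_{M-1}(Y)$ be the set of jets on which $u_1$ has order exactly $b$. It is irreducible of dimension $nM-b$. The number $\delta_M(\alpha_v)$ is the dimension of its image under the map $\phi\colon\J_{M-1}(Y)\to\J_{M-1}(\A^n)$ induced by $x$.

Let $\gamma\in W(\bar k)$ and $\Lambda=\bar k[t]/(t^M)$. In our coordinates, the tangent map of $\phi$ at $\gamma$ is the endomorphism $J(\gamma)$ of $\Lambda^n$. Its determinant has order $e$. By the elementary divisor theorem, its kernel has dimension $e$ and lies in $t^{M-e}\Lambda^n$. So the fibre of $\phi|_W$ has dimension at most $e$ at $\gamma$.

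Conversely, the ideal $t^{M-e}\Lambda$ has square zero. For $\xi\in\ker J(\gamma)$, the jet with the same centre as $\gamma$ and with coordinates $u(\gamma)+\xi$ therefore has image $\phi(\gamma)+J(\gamma)\xi=\phi(\gamma)$. It lies in $W$ because $M-e>b$.

Thus all nonempty fibres of $\phi|_W$ have dimension $e$, and $nM-\delta_M(\alpha_v)=b+e=A_\omega(v)$. The second equality follows from $A_\eta(v)=A_\omega(v)+v(g_1/g_2)/r$.
\end{proof}

The regularity of $\eta$ enters only through the following proposition.

\begin{prop}\label{p:low}
Let $\gamma$ be an admissible arc.
\begin{itemize}
\item[1)] If the centre of $\gamma$ is not the generic point of $X$, there is a divisorial valuation $w$ with the same centre such that $a(\gamma)\ge A_\eta(w)\ge1$.
\item[2)] In all cases, $a(\gamma)\ge0$.
\end{itemize}
\end{prop}

\begin{proof}
If the centre is the generic point, then $g_1(\gamma)$ and $g_2(\gamma)$ are units, so $a(\gamma)=c(\gamma)\ge0$. It remains to prove (1). Let $\gamma$ be defined over $L$, set $e=\ord_th(\gamma)$ and fix $M>2e$.

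\smallskip
\noindent{\bf Step 1.} We replace the tail of $\gamma$ by a generic one.

Let $L'=L(z_{ij}\,;\,1\le i\le n,\ j\ge0)$, where the $z_{ij}$ are indeterminates. Set
$$\zeta_i=\sum_{j\ge0}z_{ij}t^j,\qquad \tilde x_i=\sum_{j<M}x_i^{(j)}(\gamma)\,t^j+t^M\zeta_i .$$
Then $F_i(\tilde x,y_i(\gamma))$ has order at least $M$, and $F_i'(\tilde x,y_i(\gamma))$ has order at most $e$. Hensel's lemma gives $\tilde y_i\in L'[[t]]$ with $F_i(\tilde x,\tilde y_i)=0$ and $\tilde y_i\equiv y_i(\gamma)\bmod t^{e+1}$.

The orders of $h$, $g_1$ and $g_2$ at $(\tilde x,\tilde y)$ are the same as at $\gamma$. In particular $h(\tilde x,\tilde y)\ne0$, so by \eqref{e:h} the pair $(\tilde x,\tilde y)$ is an admissible arc $\tilde\gamma$ of $X$. It has the same centre as $\gamma$, and $c(\tilde\gamma)=nM-\delta_M(\gamma)\le c(\gamma)$. Hence $a(\tilde\gamma)\le a(\gamma)$.

\smallskip
\noindent{\bf Step 2.} We show that $\tilde\gamma$ is dominant and induces a divisorial valuation.

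Set $\delta=\delta_M(\gamma)$, and consider the subfield
$$E=k_M(\gamma)(t,\zeta_1,\dots,\zeta_n)=k_M(\gamma)(t,\tilde x_1,\dots,\tilde x_n)$$
of $L'((t))$, with the $t$-adic valuation. Its residue field contains $k_M(\gamma)(z_{10},\dots,z_{n0})$, which has transcendence degree $\delta+n$ over $k$. Since the valuation is nontrivial, $\trdeg_kE=\delta+n+1$. So the $\tilde x_i$ are algebraically independent and $\tilde\gamma$ is dominant.

The extension $E/k(\tilde x)$ has transcendence degree $\delta+1$, and this bounds the transcendence degree of the residue extension. The residue field of $w:=\ord_{\tilde\gamma}$ thus has transcendence degree at least $n-1$ over $k$. Also, $w$ is nontrivial by the hypothesis on the centre.

Adjoin to $k[X]$ $n-1$ elements of the valuation ring of $w$ with algebraically independent residues, and normalize. The centre of $w$ on the resulting variety has codimension one, so $w$ is divisorial.

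\smallskip
\noindent{\bf Step 3.} The arc $\tilde\gamma$ is a specialization of $\alpha_w$, and both induce $w$. Hence $a(\tilde\gamma)\ge a(\alpha_w)$. By Lemma~\ref{l:div} and the regularity of $\eta$, we have $a(\alpha_w)=A_\eta(w)\ge1$.
\end{proof}

\section{Wedges and specialization}\label{S:wedge}

A \emph{wedge} is a $k$-algebra homomorphism $\Phi\colon k[X]\to R[[t]]$, where $R$ is a complete discrete valuation ring containing $k$. Its \emph{special arc} and its \emph{generic arc} are obtained by passing to the residue field and to the fraction field of $R$. They are the images of the two points of $\Spec R$ in $\J_\infty(X)$.

We need Reguera's curve selection lemma \cite{Re}. We include a proof in the present notation.

\begin{lemma}\label{l:csl}
Let $\alpha$ be admissible with $c(\alpha)<\infty$, and suppose that $\alpha$ is a specialization of a point $\beta\ne\alpha$. Then there is a wedge with special arc $\alpha$ whose generic arc lies in $\overline{\{\beta\}}$ and is different from $\alpha$.
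\end{lemma}

\begin{proof}
We first show that the maximal ideal $\m_\alpha$ of the local ring $\O_\alpha$ of $\J_\infty(X)$ at $\alpha$ is finitely generated.

Let $e=\ord_th(\alpha)$ and $M>e$. Let $S\subset k[\J_\infty(X)]$ be the subalgebra generated by the $x_i^{(j)}$ with $j<M$ and the $y_i^{(j)}$ with $j\le e$. Let $\mathfrak p\subset S$ be the prime ideal of functions vanishing at $\alpha$, and let $K$ be the fraction field of $S/\mathfrak p$. By Lemma~\ref{l:alg} and the finiteness of $c(\alpha)$, we can choose $M$ so that the $x_i^{(j)}(\alpha)$ with $j\ge M$ are algebraically independent over $K$.

The ring $B=\O_\alpha/\mathfrak p\O_\alpha$ is a $K$-algebra. Let $(x,y)$ be the universal arc over $B$. Then $F_i'(x,y_i)$ has leading term $\varepsilon_it^{e_i}$, with $e_i\le e$ and $\varepsilon_i\in K^*$. For $j>e$, Taylor's formula gives
$$F_i\Bigl(x,\sum_{l<j}y_i^{(l)}t^l\Bigr)\equiv-\varepsilon_i\,y_i^{(j)}\,t^{j+e_i}\mod t^{j+e_i+1}.$$
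By induction on $j$, every $y_i^{(j)}$ lies in the $K$-subalgebra $B_0\subset B$ generated by the coefficients of $x$ of order at least $M$. So $B_0$ contains the image of $k[\J_\infty(X)]$. By the choice of $M$, it injects into the residue field of $\alpha$. Every function vanishing at $\alpha$ is therefore zero in $B$, that is, $\m_\alpha=\mathfrak p\O_\alpha$.

Now let $T$ be the local ring at $\alpha$ of the integral scheme $\overline{\{\beta\}}$. Its maximal ideal $\m$ is nonzero and finitely generated. The completion $\widehat T$ is then a complete Noetherian local ring, and $\widehat T/\m^j\widehat T=T/\m^j$ for all $j$. If $\widehat T$ had dimension zero, we would have $\m^j=\m^{j+1}$ for some $j$, hence $\m^j=0$ by Nakayama's lemma. This is impossible in a domain.

So $\widehat T$ has a quotient which is a one-dimensional domain. Its normalization $R$ is a complete discrete valuation ring. The homomorphism $T\to R$ is local and $\m R\ne0$, so it defines the required wedge.
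\end{proof}

We come to the central argument of the paper.

\begin{prop}\label{p:key}
Let $\Phi$ be a wedge with special arc $\alpha$ and generic arc $\beta$. Suppose that $\alpha$ is admissible, that $c(\alpha)<\infty$, and that $\alpha\ne\beta$ in $\J_\infty(X)$. Then
$$a(\beta)\le a(\alpha)-1.$$
\end{prop}

\begin{proof}
Let $\m$ be the maximal ideal of $R$ and $L$ its fraction field.

\smallskip
\noindent{\bf Step 1.} We introduce the returns.

The series $t\,\Phi(h)$ is nonzero modulo $\m$. By Weierstrass preparation, it is a unit times a distinguished polynomial. We replace $R$ by its integral closure in a splitting field of this polynomial. This is again a complete discrete valuation ring, and the points $\alpha$ and $\beta$ are unchanged. Let
$$\tau_0=0,\ \tau_1,\ \dots,\ \tau_l\in\m$$
be the distinct roots.

The substitution $t\mapsto\tau_i+t$ is an automorphism of $R[[t]]$, because $R$ is complete. Composing it with $\Phi$ and with $R[[t]]\subset L[[t]]$, we obtain an admissible arc $\gamma_i$ over $L$. We have $\gamma_0=\beta$. For $i\ge1$ the function $h$ vanishes at the centre of $\gamma_i$, so Proposition~\ref{p:low} gives
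\begin{equation}\label{e:ret}
a(\gamma_i)\ge1\qquad(1\le i\le l).
\end{equation}

Let $g$ be $g_1$ or $g_2$. Since $\Phi(g)$ divides $\Phi(h)$, it is a unit times $\prod_i(t-\tau_i)^{n_i}$ for some $n_i\in\N$. Its order along $\gamma_i$ is $n_i$, and its order modulo $\m$ is $\sum n_i$. Thus
\begin{equation}\label{e:ord}
\ord_tg(\alpha)=\sum_{i=0}^l\ord_tg(\gamma_i).
\end{equation}

\smallskip
\noindent{\bf Step 2.} We bound a transcendence degree from below.

As $\alpha\ne\beta$, some function on $\J_\infty(X)$ vanishes at $\alpha$ but not at $\beta$. Its image in $R$ is a nonzero element $\theta$ of $\m$. By Lemma~\ref{l:alg}, $\theta$ is algebraic over $k_M(\beta)$ for all large $M$. Fix such an $M$.

Set $Q=\prod_{i=0}^l(t-\tau_i)^M$. For $1\le j\le n$, let $P_j\in R[t]$ be the remainder of the Weierstrass division of $\Phi(x_j)$ by $Q$, so that $\deg P_j<(l+1)M$. Let $B\subset R$ be the $k$-subalgebra generated by $\theta$ and the coefficients of $P_1,\dots,P_n$.

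The ring $B$ is a finitely generated domain, and $B\cap\m$ is a nonzero prime ideal. Modulo $\m$, the polynomial $Q$ becomes $t^{(l+1)M}$, and $P_j$ becomes the truncation of $x_j(\alpha)$ at that order. Therefore
\begin{equation}\label{e:lower}
\trdeg_kB\ \ge\ 1+\trdeg_k\bigl(B/(B\cap\m)\bigr)\ =\ 1+\delta_{(l+1)M}(\alpha).
\end{equation}

\smallskip
\noindent{\bf Step 3.} We bound it from above.

Let $L_1\subset L$ be the field generated by $\tau_1,\dots,\tau_l$ and $k_M(\gamma_0),\dots,k_M(\gamma_l)$. We have
$$P_j(\tau_i+t)\equiv x_j(\gamma_i)\mod t^M\qquad(0\le i\le l).$$
By the Chinese remainder theorem, these congruences have a unique solution of degree less than $(l+1)M$, both over $L_1$ and over $L$. Hence $P_j\in L_1[t]$. Since $\theta$ is algebraic over $L_1$, we get
\begin{equation}\label{e:upper}
\trdeg_kB\ \le\ \trdeg_kL_1\ \le\ l+\sum_{i=0}^l\delta_M(\gamma_i).
\end{equation}

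\smallskip
\noindent{\bf Step 4.} Combining \eqref{e:lower} and \eqref{e:upper}, we find
$$\sum_{i=0}^l\bigl(nM-\delta_M(\gamma_i)\bigr)\ \le\ \bigl(n(l+1)M-\delta_{(l+1)M}(\alpha)\bigr)+l-1 .$$
Letting $M$ tend to infinity gives $\sum_ic(\gamma_i)\le c(\alpha)+l-1$. By \eqref{e:ord}, it follows that
$$a(\beta)+\sum_{i=1}^l\bigl(a(\gamma_i)-1\bigr)\ \le\ a(\alpha)-1 .$$
The terms of the sum are nonnegative by \eqref{e:ret}, whence the proposition.
\end{proof}

\begin{cor}\label{c:spec}
Let $\alpha$ be admissible with $c(\alpha)<\infty$. If $\alpha$ is a specialization of a point $\beta\ne\alpha$, then $a(\beta)\le a(\alpha)-1$.
\end{cor}

\begin{proof}
Lemma~\ref{l:csl} and Proposition~\ref{p:key} give a point $\alpha_1\in\overline{\{\beta\}}$ which specializes to $\alpha$ and satisfies $a(\alpha_1)\le a(\alpha)-1$. It is admissible and $c(\alpha_1)<\infty$. If $\alpha_1\ne\beta$, we repeat the argument with $\alpha_1$ in place of $\alpha$. Since $a\ge0$ by Proposition~\ref{p:low}, we reach $\beta$ after finitely many steps.
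\end{proof}

We now let $X$ be arbitrary. The first part of the next theorem is Theorem~\ref{i:main}.

\begin{thm}\label{t:main}
Let $v$ be a divisorial valuation over a variety $X$, and let $\eta$ be a pluricanonical form which is regular over a neighbourhood of the centre of $v$.
\begin{itemize}
\item[1)] If $w$ is divisorial and $C(v)\subsetneq C(w)$, then $A_\eta(w)\le A_\eta(v)-1$.
\item[2)] Let $Z\subsetneq X$ be a closed subset containing the centre of $v$. If $C(v)$ is not an irreducible component of $\pi_X^{-1}(Z)$, then $A_\eta(w)\le A_\eta(v)-1$ for some divisorial valuation $w$ whose centre lies in $Z$ and specializes to that of $v$.
\item[3)] We have $\codim C(v)\le A_\eta(v)$.
\end{itemize}
\end{thm}

\begin{proof}
If $U$ is an open neighbourhood of the centre of $v$, then $\J_\infty(U)=\pi_X^{-1}(U)$ contains all generizations of $\alpha_v$. So we may suppose that $X$ is affine and that $\eta$ is regular over $X$. By Lemma~\ref{l:div}, $c(\alpha_v)$ is finite and $a(\alpha_v)=A_\eta(v)$.

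For (1), apply Corollary~\ref{c:spec} to $\beta=\alpha_w$. In (2), the point $\alpha_v$ has a proper generization $\beta$ centred in $Z$; apply Corollary~\ref{c:spec}, and then Proposition~\ref{p:low},(1) to $\beta$. For (3), the function $a$ is nonnegative and drops by at least one at each step of a chain of proper generizations.
\end{proof}

\section{Consequences of Theorem \ref{t:main}}\label{S:csq}

\subsection*{Nef models}
On a nef model, log discrepancies are approximated by regular forms.

\begin{lemma}\label{l:forms}
Let $f\colon Y\to X$ be a nef model over an affine variety, and let $v$ be a divisorial valuation over $X$. For every $\epsilon>0$, there is a form $\eta$, regular over $X$, such that $A_\eta(v)\le A_Y(v)+\epsilon$ and $A_\eta(w)\ge A_Y(w)$ for every divisorial valuation $w$ over $X$.
\end{lemma}

\begin{proof}
Let $H$ be an $f$-ample Cartier divisor. As $f$ is birational and $X$ is affine, $\O_Y(-H)$ has a nonzero section. Let $F$ be its divisor.

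For a rational number $\rho>0$, the divisor $K_Y-\rho F$ is $f$-ample, hence ample. So $r(K_Y-\rho F)$ is globally generated for sufficiently divisible $r$. A section which does not vanish at the centre of $v$ on $Y$ gives a form $\eta$ of weight $r$ whose divisor on $Y$ is $r\rho F+G$, with $G$ effective and $v(G)=0$. For every $w$,
$$A_\eta(w)=A_Y(w)+\rho\,w(F)+\frac{w(G)}r\ \ge\ A_Y(w).$$
Since $Y$ is canonical, $\eta$ is regular over $X$. It remains to choose $\rho$ with $\rho\,v(F)\le\epsilon$.
\end{proof}

The following statement contains Theorem~\ref{i:nef}.

\begin{thm}\label{t:nef}
Let $f\colon Y\to X$ be a nef model and $v$ a divisorial valuation over $X$.
\begin{itemize}
\item[1)] If $w$ is divisorial and $C(v)\subsetneq C(w)$, then $A_Y(w)\le A_Y(v)-1$.
\item[2)] Let $Z\subsetneq X$ be closed, and let $\mu$ be the infimum of $A_Y$ on the divisorial valuations centred in $Z$. If $v$ is centred in $Z$ and $A_Y(v)<\mu+1$, then $C(v)$ is an irreducible component of $\pi_X^{-1}(Z)$.
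\item[3)] We have $\codim C(v)\le A_Y(v)$, with equality if $Y$ is smooth at the centre of $v$.
\end{itemize}
\end{thm}

\begin{proof}
We may replace $X$ by an affine neighbourhood of the centre of $v$; this does not decrease $\mu$. Apply Theorem~\ref{t:main} to the forms of Lemma~\ref{l:forms} and let $\epsilon$ tend to zero. This proves everything except the equality in (3).

Let $Y'\subset Y$ be a smooth affine neighbourhood of the centre of $v$, with \'etale coordinates, and let $\alpha'\in\J_\infty(Y')$ be the lift of $\alpha_v$. We apply Lemma~\ref{l:div} to $Y'$, taking these coordinates for $x_1,\dots,x_n$. It shows that for large $M$ the image of $\alpha'$ in $\J_{M-1}(Y')$ has codimension $A_Y(v)$.

The projection $\J_\infty(Y')\to\J_{M-1}(Y')$ is flat. By going down, $\alpha'$ has a chain of proper generizations of length $A_Y(v)$. These arcs are dominant, and a dominant arc of $X$ has only one lift to $Y$. Their images in $\J_\infty(X)$ are therefore distinct, so $\codim C(v)\ge A_Y(v)$.
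\end{proof}

\begin{cor}\label{c:term}
Let $D$ be a divisor over $X$ centred in $X_\sing$. Then $C(\ord_D)$ is a Nash component in each of the following cases.
\begin{itemize}
\item[1)] $D$ is a divisor on a nef model over $X$.
\item[2)] $X$ has terminal singularities and $D$ has discrepancy at most one.
\item[3)] $X$ has canonical singularities and $D$ has minimal discrepancy among the divisors centred in $X_\sing$.
\end{itemize}
\end{cor}

\begin{proof}
We use Theorem~\ref{t:nef},(2) with $Z=X_\sing$. In case (1), $A_Y(\ord_D)=1\le\mu$. In the other cases we take $Y=X$. In case (2), if $rK_X$ is Cartier, then $\mu\ge1+1/r$, while $A_X(\ord_D)\le2$. In case (3), $A_X(\ord_D)=\mu$.
\end{proof}

\subsection*{Surfaces}
A surface $X$ has a minimal resolution $f\colon Y\to X$; see \cite{Li69,Li78}. Over any affine open subset of $X$ it is projective, and $K_Y$ is $f$-nef. Theorem~\ref{t:nef},(1), being local on $X$, applies to it.

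\begin{thm}\label{t:surf}
Let $f\colon Y\to X$ be the minimal resolution of a surface over $k$. Then the Nash components of $X$ are in bijection with the irreducible components of $f^{-1}(X_\sing)$, and the Nash map is bijective.
\end{thm}

\begin{proof}
We use the notation of Lemma~\ref{l:res}, and suppose that $C(v_i)\subset C(v_j)$ with $i\ne j$. The inclusion is strict, so $A_Y(v_j)\le A_Y(v_i)-1$ by Theorem~\ref{t:nef},(1). Now $A_Y(v_i)$ is $1$ if $Z_i$ is a curve and $2$ if $Z_i$ is a point. So $Z_i$ is a point $y$ and $Z_j$ is a curve not containing $y$. If $X$ is normal, all the components are curves, and we already have a contradiction.

In general, we may suppose that $X$ is affine. The point $y$ is isolated in its fibre. It is therefore a whole fibre of the proper morphism $Y\to\Spec\Gamma(Y,\O_Y)$, whose fibres are connected. Hence there is $\varphi\in\Gamma(Y,\O_Y)$ which vanishes on $Z_j$ but not at $y$.

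Let $\eta$ be regular over $X$, as given by Lemma~\ref{l:forms}. All the forms $\varphi^m\eta$ are regular over $X$. The number $A_{\varphi^m\eta}(v_i)$ does not depend on $m$, whereas $A_{\varphi^m\eta}(v_j)$ tends to infinity. This contradicts Theorem~\ref{t:main},(1). We conclude by Lemma~\ref{l:res}.
\end{proof}

\section{Applications to nilpotent orbits, and remarks}\label{S:app}

From now on $k=\C$. Let $G$ be a connected reductive group with Lie algebra $\g$, and let $\O$ be a nonzero nilpotent orbit. The singular locus of $\overline\O$ is $\overline\O\setminus\O$; see \cite{MY} and the references there.

Suppose that the moment map $f\colon T^*(G/P)\to\overline\O$ is birational for some parabolic subgroup $P$. It is then a resolution with trivial canonical class, hence a nef model. By Theorem~\ref{t:nef},
\begin{equation}\label{e:spr}
\codim C(v)=A_{T^*(G/P)}(v)
\end{equation}
for every divisorial valuation $v$ over $\overline\O$.

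\subsection*{Even orbits}
Let $\g=\bigoplus\g(i)$ be the Dynkin grading attached to an $\mathfrak{sl}_2$-triple through $e\in\O$. Let $G(0)\subset P$ be the connected subgroups with Lie algebras $\g(0)\subset\g(\ge0)$. The orbit is \emph{even} if $\g(i)=0$ for all odd $i$.

\begin{prop}\label{p:even}
If $\O$ is even, the Nash map of $\overline\O$ is bijective, and the Nash components correspond to the irreducible components of $\g(2)\setminus G(0).e$.
\end{prop}

\begin{proof}
The Jacobson--Morozov resolution $f\colon G\times_P\g(\ge2)\to\overline\O$ is here the moment map of $T^*(G/P)$, and $\O\cap\g(\ge2)=P.e=G(0).e+\g(>2)$; see \cite{CM,Pa}. The stabilizer of $e$ in $G(0)$ is reductive. So the open orbit $G(0).e$ is affine, and its complement in $\g(2)$ has pure codimension one. Thus $f^{-1}(\overline\O\setminus\O)$ is a divisor. We conclude by Corollary~\ref{c:term},(1) and Lemma~\ref{l:res}.
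\end{proof}

\subsection*{Type $\mathbf{A}$}
Let $\lambda\ne(1^N)$ be a partition of $N$, and $\O_\lambda\subset\mathfrak{sl}_N(\C)$ the corresponding orbit. A column length of $\lambda$ is called \emph{simple} if exactly one column has this length, and \emph{multiple} otherwise. Two distinct column lengths are \emph{neighbours} if no column length lies strictly between them. Let $s(\lambda)$ be the number of distinct column lengths, and $p(\lambda)$ the number of pairs of simple lengths which are neighbours.

\begin{thm}\label{t:A}
The Nash map of $\overline{\O_\lambda}$ is bijective, and there are $\lambda_1-s(\lambda)+p(\lambda)$ Nash components.
\end{thm}

The exceptional locus of $T^*(G/P)$ now has components of higher codimension, and their number depends on $P$. They were described by Baur and Hille \cite{BH}. We make a particular choice of $P$ and derive what we need directly.

\begin{proof}
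We list the column lengths $d_1,\dots,d_\ell$, with $\ell=\lambda_1$, in three successive groups. The first contains each multiple length once. The second contains the simple lengths in increasing order. The third contains the remaining $\lambda_1-s(\lambda)$ columns.

\smallskip
\noindent{\bf Step 1.} We describe the resolution by lattices, following \cite{Lu}.

Let $L_0=\C[[z]]^N$. Let $\widetilde Y$ be the variety of chains of lattices $L_0\supset L_1\supset\dots\supset L_\ell$ with $zL_{j-1}\subset L_j$ and $\dim L_{j-1}/L_j=d_j$. It is an iterated Grassmann bundle.

Let $Y\subset\widetilde Y$ be the open subset where $\C^N\to L_0/L_\ell$ is bijective. Over $Y$, multiplication by $z$ and the flag $(L_j/L_\ell)_j$ can be transported to $\C^N$. This identifies $Y$ with $T^*(G/P)$, for $P$ of type $(d_1,\dots,d_\ell)$, and gives the Springer resolution $f\colon Y\to\overline{\O_\lambda}$.

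Call $L_j$ \emph{generic} if the Jordan type of $z$ on $L_0/L_j$ has column lengths $d_1,\dots,d_j$. Let $\mathcal E\subset\widetilde Y$ be the locus where $L_\ell$ is not generic, so that $\mathcal E\cap Y=f^{-1}(\overline{\O_\lambda}\setminus\O_\lambda)$. Every orbit of $\mathrm{GL}(L_0)$ in $\widetilde Y$ meets $Y$. The irreducible components of $\mathcal E$ and of $\mathcal E\cap Y$ therefore correspond.

For $1\le b<N$, the inclusion $L_j\subset L_{j-1}$, divided by $z^{\max(d_j-b,0)}$ after taking exterior powers, induces a map of vector bundles
$$\psi_j^b\colon\textstyle\bigwedge^{N-b}(L_j/zL_j)\longrightarrow\bigwedge^{N-b}(L_{j-1}/zL_{j-1}).$$
It has rank one if $d_j=b$. By the elementary divisor theorem, $L_j$ is generic if and only if $\psi_1^b\cdots\psi_j^b\ne0$ for all $b$.

\smallskip
\noindent{\bf Step 2.} We decompose $\mathcal E$ according to the first lattice which is not generic.

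Suppose that $L_{j-1}$ is generic, of type $\nu$. Choose a basis $(e_i)$ of $L_0$ such that $(z^{\nu_i}e_i)$ is a basis of $L_{j-1}$. Set $V=L_{j-1}/zL_{j-1}$ and $U=L_j/zL_{j-1}$. For $b\in\{d_1,\dots,d_{j-1}\}$, let $V_b\subset V$ be the image of $L_{j-1}\cap z^{\nu_b}L_0$. It is spanned by the first $b$ basis vectors. We say that $U$ is \emph{transverse} to $V_b$ if $V_b\to V/U$ has maximal rank.

The map $\psi_1^b\cdots\psi_{j-1}^b$ factors through $\bigwedge^{N-b}(V/V_b)$. The image of $\psi_j^b$ is $\bigwedge^{N-b}U$ if $d_j\le b$, and $\bigwedge^{N-d_j}U\wedge\bigwedge^{d_j-b}V$ if $d_j\ge b$. Hence $\psi_1^b\cdots\psi_j^b=0$ when $U$ is not transverse to $V_b$. If $U$ is transverse to all the $V_b$, we can choose $(e_i)$ so that the last $N-d_j$ basis vectors of $V$ span $U$, and then $L_j$ is generic.

It is enough to test transversality for the largest $b\le d_j$ and the smallest $b\ge d_j$ in $\{d_1,\dots,d_{j-1}\}$, when they exist. For these values of $b$, let $Z_{j,b}$ be the set of chains such that $L_{j-1}$ is generic and $U$ is not transverse to $V_b$. The latter condition defines a Schubert variety, so $Z_{j,b}$ is irreducible of codimension $|d_j-b|+1$. We have $\mathcal E=\bigcup Z_{j,b}$. In particular, $\mathcal E$ has exactly one divisorial component for each $j$ in the third group.

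\smallskip
\noindent{\bf Step 3.} We show that $\mathcal E$ has at most $p(\lambda)$ other components.

Suppose that $b$ is multiple, and let $i<i'$ be its first and last positions. If $j$ is in the third group then $b=d_j$; otherwise $j$ precedes the third group, which contains $i'$. In both cases $i<j\le i'$. On $Z_{j,b}$ we have $\psi_1^b\cdots\psi_i^b\ne0$ and $\psi_1^b\cdots\psi_j^b=0$. As $\psi_i^b$ has rank one, $\psi_i^b\cdots\psi_j^b=0$, and hence
$$\psi_i^b\cdots\psi_{i'}^b=0\quad\text{on }Z_{j,b}.$$
Both extreme factors have rank one, so this product is a section of a line bundle on $\widetilde Y$. Its zero locus is a divisor contained in $\mathcal E$. Thus $Z_{j,b}$ lies in a divisorial component of $\mathcal E$.

Suppose that $b$ is simple. Then $j$ is in the second group and $b<d_j$. All lengths smaller than $d_j$ occur before position $j$, so $b$ and $d_j$ are neighbours. There are $p(\lambda)$ such sets $Z_{j,b}$.

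\smallskip
\noindent{\bf Step 4.} We exclude inclusions between the sets of Lemma~\ref{l:res}.

Let $b<b'$ be simple lengths which are neighbours. Replacing them by $b-1$ and $b'+1$ moves one box between adjacent columns. This gives a partition $\lambda'$ covered by $\lambda$ in the dominance order. So $\overline{\O_{\lambda'}}$ is an irreducible component of the singular locus, of codimension $2(b'-b+1)\ge4$.

Each of these $p(\lambda)$ varieties is the image of a component of $\mathcal E\cap Y$. It is not the image of a divisor, because $f$ is semismall \cite{BM}. By Step 3, there are exactly $p(\lambda)$ non-divisorial components, and they map onto these varieties, one onto each.

In the notation of Lemma~\ref{l:res}, an inclusion $C(v_i)\subset C(v_j)$ implies $f(Z_i)\subset f(Z_j)$. If $Z_i$ is not a divisor, this forces $i=j$ by the preceding paragraph. If $Z_i$ is a divisor, then $i=j$ by Corollary~\ref{c:term},(1). The theorem follows from Lemma~\ref{l:res}.
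\end{proof}

\subsection*{Examples and a question}

\begin{ex}
Let $\O$ be the minimal orbit of $\mathfrak{sl}_N(\C)$, with $N\ge3$. By \cite{MY}, for every $m\ge1$ the $m$-jets centred at $0$ form a set of dimension at least that of the main component of $\J_m(\overline\O)$. The arcs centred at $0$ form the set $C(v)$, where $v$ is the order of vanishing along the zero section of $T^*\mathbb P^{N-1}$. By \eqref{e:spr}, this set has codimension $N-1=\frac12\dim\O$.
\end{ex}

\begin{ex}
The bounds in Theorem~\ref{t:nef} are sharp. The hypersurface $x_1^3+x_2^3+x_3^3+x_4^3+x_5^6=0$ is terminal, and it is resolved by two point blow-ups. The exceptional divisors $D_1$ and $D_2$ have log discrepancies $2$ and $3$. Ishii and Koll\'ar \cite{IK} showed that $C(\ord_{D_2})\subset C(\ord_{D_1})$. So equality occurs in part (1), and the strict inequality in part (2) cannot be relaxed.
\end{ex}

Theorem~\ref{t:nef} restricts the inclusions between divisorial sets on every nilpotent orbit closure, but it does not determine the essential divisors. We have not settled the following.

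\begin{question}
Is the Nash map of $\overline\O$ bijective for the orbits which are not even, outside type $\mathbf{A}$?
\end{question}

\end{document}
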